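\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\fk}{\mathfrak}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\Lk}{\mathrm{Lk}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The Cartan--Helgason Theorem in Infinite Dimensions]
{Conical Distributions and the Cartan--Helgason Theorem in Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 43A85; Secondary: 22E46, 32S60}

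\begin{abstract}
Let $G/K$ be a Riemannian symmetric space of the noncompact type and $\Xi=G/MN$ its space of horocycles. An irreducible finite-dimensional representation is spherical exactly when it is conical. We prove an infinite-dimensional form of this theorem for every semisimple symmetric space dual to $G/K$. It applies to all irreducible representations with regular infinitesimal character, and to all irreducible representations when $G$ is split. The invariant distribution vectors are the twisted orientations of the real part of an orbit in the complexification of $\Xi$ whose links vanish in intersection homology. In particular, cohomological unitary representations have multiplicity at most one on every semisimple symmetric space. We also show that conical distributions alone do not give such a theorem. The group $\mathrm{SL}(6,\C)$ has a conical representation which is spherical for no $\mathrm{SU}(p,q)$, and a conical distribution which is not a limit of linear combinations of those constructed by Helgason.
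\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Our subject is the relation between spherical and conical representations of infinite dimension. Let $G_c$ be a simply connected complex semisimple Lie group. Let $G$ be a noncompact real form, with Cartan involution $\theta$, Cartan decomposition $\fk g=\fk k+\fk p$ and Iwasawa decomposition $G=KAN$. As in \cite{GGA} and \cite{GASS}, $M$ is the centralizer of $A$ in $K$, $W$ is the Weyl group, and $\rho$ is half the sum of the positive restricted roots with multiplicity. We put $P=MAN$. A subscript $c$ denotes complexification.

The space of horocycles in $G/K$ is $\Xi=G/MN$, with base point $\xi_0$. A distribution or hyperfunction $u$ on $\Xi$ has \emph{type} $\lambda\in\fk a_c^*$ if
$$
u(ga\cdot\xi_0)=e^{(\lambda-\rho)(\log a)}\,u(g\cdot\xi_0)\qquad(g\in G,\ a\in A).
$$
(Our $\lambda$ is the $i\lambda$ of \cite{GASS}.) A \emph{conical distribution} is an $MN$-invariant distribution of some type $\lambda$. An irreducible representation of $G$ is \emph{conical} if it has a nonzero $MN$-fixed distribution vector.

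By the Cartan--Helgason theorem (\cite{GGA}, Chapter V), an irreducible finite-dimensional representation has a $K$-fixed vector if and only if it is conical. Helgason \cite{Duality} introduced conical distributions in order to pursue this correspondence in infinite dimensions. He constructed meromorphic families $\Psi_{\lambda,s}$ $(s\in W)$ which give a basis of the conical distributions for generic $\lambda$. The exceptional $\lambda$ were treated in rank one in \cite{Duality} and \cite{Hu}. Gonzalez \cite{Gon} obtained the corresponding generic and rank one results for flat horocycles.

A discrete series representation of $\mathrm{PSL}(2,\R)$ is conical and has no $K$-fixed vector, but it has a distribution vector fixed by $\mathrm{SO}_0(1,1)$. Thus in infinite dimensions one must allow the other real forms of $K_c$. Let $\sigma$ be an involution of $G$ commuting with $\theta$. Let $G^d\subset G_c$ be the real form with Lie algebra $\fk g^{\theta\sigma}+i\,\fk g^{-\theta\sigma}$. The fixed group $K^d$ of $\sigma$ in $G^d$ is maximal compact, with complexification $L_c=G_c^\sigma$. The identity component $H^d$ of the fixed group of $\theta$ in $G^d$ is a real form of $K_c$. Up to finite covering, every semisimple symmetric space of a connected linear group arises as such a $G^d/H^d$ (\cite{FJ}).

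For an irreducible $(\fk g_c,K^d)$-module $V$, put
$$
\cM(V)=\Hom_{\fk g_c,K^d}\bigl(V,\,C^\infty(G^d/H^d)\bigr).
$$
This is the space of $H^d$-fixed distribution vectors, and it is also the dual of $V/\fk k_cV$ (\cite{BD}). It has finite dimension (\cite{Ban1}). We call $V$ \emph{spherical} if $\cM(V)\ne0$. The problem is to determine $\cM(V)$ from the parameters of $V$.

Earlier work treats particular series of representations or particular spaces. For the discrete series of $G^d/H^d$ see \cite{FJ}, \cite{OM} and \cite{Bien}, and for induced representations in general position see \cite{Ban2} and \cite{CC}. Necessary conditions for $\mathrm{GL}(n,\C)/\mathrm U(p,q)$ are in \cite{FLO}, and the Gelfand property of complex symmetric pairs is the subject of \cite{LXY}. Li \cite{Li} interprets multiplicities as fibers of a regular holonomic module on $G_c/K_c$, leaving open the computation of that module.

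Our main result (Theorems \ref{T:main} and \ref{T:split}) determines $\cM(V)$ on every $G^d/H^d$ when $V$ has regular infinitesimal character, and for all $V$ when $G$ is split. The Beilinson--Bernstein parameter of $V$ gives an orbit $Q$ in the complexification of $\Xi$ and a local system $\cL$ on it. We prove that $\cM(V)$ is the space of those $\cL$-twisted orientations of $Q\cap\Xi$ whose links, along the boundary of $Q$, are zero in intersection homology. For finite-dimensional $V$ this is the Cartan--Helgason theorem. In Section 6 we evaluate the condition for small resolutions and for cone singularities.

Section 2 shows that the conical property alone cannot give the answer. For $\mathrm{SL}(6,\C)$ there is a conical representation which is spherical for no $\mathrm{SU}(p,q)$. It produces a conical distribution that no limiting process can obtain from the $\Psi_{\lambda,s}$. We do not classify the conical distributions for exceptional $\lambda$. For singular infinitesimal character and non-split $G$ we obtain only the less explicit Proposition \ref{T:general}.

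The idea of passing to the boundary of $G/K$ is due to Flensted-Jensen \cite{FJ} and Oshima--Matsuki \cite{OM}. Bien \cite{Bien}, whose work is the closest to ours, combined it with localization, chiefly for closed orbits. What is added here is the treatment of arbitrary orbits and of their singularities. Cohomology of perverse sheaves with real supports was used for hyperplane arrangements in \cite{KaSch}. The intersection homology theories for real varieties in \cite{MP} and \cite{Hone} have coefficients modulo $2$ and are not used here.

We need some further notation. Put
$$
\Xi_c=G_c/M_cN_c,\qquad X=G_c/P_c,\qquad T=A_c/(A_c\cap M_c),\qquad \nu=\dim\Xi .
$$
Then $\Xi_c\to X$ is a principal $T$-bundle defined over $\R$, and $\Xi$ is a connected component of the real points of $\Xi_c$. The manifold $\Xi\cong K/M\times A$ is orientable, being diffeomorphic to the regular set in $\fk p$. The group $L_c\times T$ has finitely many orbits in $\Xi_c$, and complex conjugation permutes them. If an orbit $Q$ meets $\Xi$, it is therefore stable under conjugation. In that case $Q\cap\Xi$ is a manifold of real dimension $\dim_\C Q$ with finitely many components. We write $\ori$ for the orientation sheaf of a real manifold.

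Finally, let $C$ be the set of $\lambda\in\fk a_c^*$ such that, for every positive restricted root $\alpha$, either $\mathrm{Re}\,\langle\lambda,\alpha\rangle>0$ or $\langle\lambda,\alpha\rangle\in i\R_{\ge0}$. It meets each $W$-orbit exactly once. The roots orthogonal to an element of $C$ are spanned by simple roots.

\section{Conical Distributions}

In this section $G=\mathrm{SL}(n,\C)$, $P$ is upper triangular, and $\kappa$ is complex conjugation of the matrix entries. Then $\kappa$ acts on $\Xi$.

For $\lambda$ in a suitable open set, $\Psi_{\lambda,s}$ is, up to a scalar, an integral over $Nm_sA\cdot\xi_0$. The measure is the product of an $N$-invariant measure and a character of $A$ times Haar measure. The representative $m_s$ of $s$ can be taken to be a real matrix, so this distribution is fixed by $\kappa$. By analytic continuation, $\kappa$ fixes every element of the closed linear span $\mathcal H$ of all the $\Psi_{\lambda,s}$. Note that $\mathcal H$ contains all their residues and all their derivatives in $\lambda$.

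For integers $a,b$, let $(a,b)$ denote the character $z\mapsto z^a\bar z^b$ of $\C^\times$. We use $\times$ for normalized smooth induction from upper triangular parabolic subgroups of $\mathrm{GL}(n,\C)$. A product of characters $(a_i,a_i)$ is a spherical principal series representation. We use the following standard facts (\cite{Duflo}, \cite{BG}).

\begin{enumerate}
\item[(A)] Let $a>a'$. If $b<b'$, then $(a,b)\times(a',b')\cong(a',b')\times(a,b)$. If $b>b'$, then $(a,b')\times(a',b)$ is a subrepresentation of $(a,b)\times(a',b')$. It is also the quotient of $(a',b')\times(a,b)$ by a nonzero finite-dimensional subrepresentation.

\item[(B)] Let $\mathbf m=\{(a_i,b_i)\}$, with the $a_i$ distinct and the $b_i$ distinct. To $\mathbf m$ corresponds an irreducible representation $\pi(\mathbf m)$, and different sets give inequivalent representations. Composition with $\kappa$ reverses each pair. The constituents of the product of the characters in $\mathbf m$ are the $\pi(\mathbf m')$ with $\mathbf m'$ obtained from $\mathbf m$ by a sequence of exchanges
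$$
(a,b),\,(a',b')\ \longrightarrow\ (a,b'),\,(a',b)\qquad(a>a',\ b>b').
$$
If no exchange is possible, the product is irreducible.
\end{enumerate}

Let $R:S'\to S$ be a nonzero continuous intertwining operator between spherical principal series. Integration over $A$ against a character gives a $G$-map $\varphi\mapsto f_\varphi$ of $C_c^\infty(\Xi)$ onto $S'$, commuting with $\kappa$. Hence
\begin{equation}\label{E:conical}
\Psi_R(\varphi)=(Rf_\varphi)(e)
\end{equation}
is a nonzero conical distribution, and $\kappa\Psi_R=\Psi_{\kappa R\kappa}$.

\begin{lemma}\label{T:double}
Suppose that $a_i>b_j$ for all $i,j$. Then
$$
(a_1,b_1)\times\cdots\times(a_k,b_k)\times(b_1,a_1)\times\cdots\times(b_k,a_k)
$$
is a subrepresentation of $(a_1,a_1)\times(b_1,b_1)\times\cdots\times(a_k,a_k)\times(b_k,b_k)$.
\end{lemma}

\begin{proof}
By (A), $(a_i,a_i)\times(b_i,b_i)$ contains $(a_i,b_i)\times(b_i,a_i)$. Since $a_j>b_i$ and $b_j<a_i$, each factor $(b_i,a_i)$ can be moved past each factor $(a_j,b_j)$.
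\end{proof}

\begin{theorem}\label{T:exotic}
\begin{enumerate}
\item The group $\mathrm{SL}(6,\C)$ has an irreducible conical representation with no nonzero distribution vector fixed by any $\mathrm{SU}(p,q)$, $p+q=6$.
\item For $G=\mathrm{SL}(n,\C)$ with $n\ge6$, there is a nonzero conical distribution $\Psi$ with $\kappa\Psi=-\Psi$. In particular, $\Psi\notin\mathcal H$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{T:double}, the spherical principal series
$$
S=(6,6)\times(3,3)\times(4,4)\times(1,1)\times(5,5)\times(2,2)
$$
contains $(6,3)\times(4,1)\times(5,2)\times(3,6)\times(1,4)\times(2,5)$. Apply (A) to the first two and to the last two factors. We find that $S$ contains
\begin{equation}\label{E:degenerate}
(6,1)\times(4,3)\times(5,2)\times(3,6)\times F,
\end{equation}
where $F\subset(1,4)\times(2,5)$ has finite dimension. Let $\pi=\pi(\mathbf m)$ be an irreducible subrepresentation of \eqref{E:degenerate}.

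No exchange is possible among $(6,1)$, $(5,2)$, $(4,3)$. Nor is one possible between one of these and a pair $(a,b)$ with $a\le3$ and $b\ge4$. So by (B), $\mathbf m$ contains these three pairs. If $\pi\circ\kappa\cong\pi$, then $\mathbf m=\{(i,7-i)\}$, and $\pi$ is a full principal series representation. This is impossible: \eqref{E:degenerate} is induced from a finite-dimensional representation of a non-minimal parabolic subgroup, so it has smaller Gelfand--Kirillov dimension. Thus
$$
\pi\circ\kappa\not\cong\pi .
$$

The restriction of $\pi$ to $\mathrm{SL}(6,\C)$ is irreducible, and evaluation at $e$ shows that it is conical. The scalars of modulus one act trivially on $S$, so an $\mathrm{SU}(p,q)$-fixed distribution vector would be fixed by $\mathrm U(p,q)$. By a theorem of Aizenbud and Lapid (\cite{FLO}, Appendix B), an irreducible representation of $\mathrm{GL}(n,\C)$ with such a vector is equivalent to its composition with $\kappa$. This proves (1).

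The contragredient of $\pi$, composed with $g\mapsto{}^tg^{-1}$, has the same character as $\pi$ and so is equivalent to it. Applying this operation to the inclusion $\pi\subset S$, we obtain a spherical principal series $S'$ mapping onto $\pi$. Let $R_0:S'\to S$ be the composite. The image of $\kappa R_0\kappa$ is equivalent to $\pi\circ\kappa$, so $R=R_0-\kappa R_0\kappa$ is not zero. Since $\kappa R\kappa=-R$, the distribution \eqref{E:conical} proves (2) for $n=6$. For $n>6$, multiply $S'$ and $S$ by $n-6$ copies of $(0,0)$ and use the operator induced by $R$.
\end{proof}

\section{The Space of Joint Eigenfunctions}

We return to general $G$ and $\sigma$. The spaces $G/K$ and $G^d/H^d$ have the same algebra $\mathbb D\cong S(\fk a_c)^W$ of invariant differential operators. Let $\cE_\lambda(G/K)$ and $\cE_\lambda(G^d/H^d)$ be the joint eigenspaces, and put
$$
\cM_\lambda(V)=\Hom_{\fk g_c,K^d}\bigl(V,\,\cE_\lambda(G^d/H^d)\bigr).
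$$

Extend $\fk a_c$ by a Cartan subalgebra of $\fk m_c$ to a Cartan subalgebra $\fk h$ of $\fk g_c$, and choose compatible positive roots. Let $\rho_{\fk m}$ be half the sum of the positive roots of $\fk m_c$. We label infinitesimal characters so that the center $Z$ of $U(\fk g_c)$ acts on $\cE_\lambda$ with parameter
$$
\Lambda=\lambda+\rho_{\fk m}\in\fk h^* .
$$
The map $Z\to\mathbb D$ is onto unless $G/K$ has one of four exceptional spaces as a factor (\cite{He92}). When it is onto, $\cM(V)=\cM_\lambda(V)$ for a single $\lambda\in C$. In general we have the following.

\begin{lemma}\label{T:sum}
If $V$ has regular infinitesimal character, then
$\cM(V)=\bigoplus_{\lambda\in C}\cM_\lambda(V)$.
\end{lemma}

\begin{proof}
Let $I\subset Z$ be the annihilator of $V$. Then $\cM(V)$ is a module over $\mathbb D/I\mathbb D$. Averaging over $W$ shows that this ring embeds in $S(\fk a_c)/IS(\fk a_c)$. The latter is a quotient of $S(\fk h)/IS(\fk h)$, by restriction to $\fk a_c^*+\rho_{\fk m}$. By regularity, $S(\fk h)/IS(\fk h)$ is a finite product of copies of $\C$. Hence so is $\mathbb D/I\mathbb D$.
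\end{proof}

Let $\cD$ be the sheaf of differential operators on $\Xi_c$. The left action of $G_c$ and the right action of $T$ define a homomorphism $U(\fk g_c)\otimes S(\fk a_c)\to\cD$. Put
$$
\cN_\lambda(V)=\cD\otimes_{U(\fk g_c)\otimes S(\fk a_c)}(V\otimes\C_{\lambda-\rho}).
$$
This is the pullback to $\Xi_c$ of $\cD_\lambda\otimes_{U(\fk g_c)}V$. Here $\cD_\lambda$ is the sheaf of twisted differential operators on $X$ which acts on functions of type $\lambda$. Pullback to $\Xi_c$ is exact and preserves simple modules. Since $L_c$ has finitely many orbits on $X$, the module $\cN_\lambda(V)$ is regular holonomic (see \cite{BB2}, \cite{Ka}). Its complex of holomorphic solutions
$$
\cP_\lambda(V)=R\mathcal Hom_{\cD}\bigl(\cN_\lambda(V),\mathcal O\bigr)[\nu]
$$
is therefore a perverse sheaf, constructible along the orbits of $L_c\times T$. We write $H^k_\Xi$ for hypercohomology with supports in $\Xi$.

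\begin{proposition}\label{T:general}
For every $V$ and every $\lambda\in C$,
$$
\cM_\lambda(V)\cong H^0_\Xi\bigl(\Xi_c,\cP_\lambda(V)\bigr).
$$
\end{proposition}

\begin{proof}
Flensted-Jensen's duality (\cite{FJ}, Theorem 2.3) identifies the $K^d$-finite smooth functions on $G^d/H^d$ with certain smooth functions on $G/K$. These are the functions which generate, under the identity component of $G^\sigma$, a finite-dimensional representation extending holomorphically to $L_c$. The identification commutes with $U(\fk g_c)$ and with $\mathbb D$. The elements of $\cE_\lambda(G/K)$ are analytic, so the image of any $\fk g_c$-map $V\to\cE_\lambda(G/K)$ consists of such functions. Hence
$$
\cM_\lambda(V)\cong\Hom_{\fk g_c}\bigl(V,\cE_\lambda(G/K)\bigr).
$$

Since $\mathrm{Re}\,\lambda$ is dominant, the dual Radon transform $u\mapsto\int_Ku(gk\cdot\xi_0)\,dk$ is a bijection from the hyperfunctions of type $\lambda$ onto $\cE_\lambda(G/K)$ (\cite{K6}). Let $\cB$ be the sheaf of hyperfunctions on $\Xi$, extended by zero to $\Xi_c$. By the definition of $\cN_\lambda(V)$, we obtain
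\begin{equation}\label{E:hyper}
\cM_\lambda(V)\cong\Hom_{\cD}\bigl(\cN_\lambda(V),\cB\bigr).
\end{equation}
As $\Xi$ is orientable, $\cB\cong R\Gamma_\Xi(\mathcal O)[\nu]$ (\cite{KS}, Chapter XI). The functor $R\Gamma_\Xi$ commutes with $R\mathcal Hom_{\cD}(\cN_\lambda(V),\,\cdot\,)$, and the proposition follows.
\end{proof}

To identify $\cP_\lambda(V)$, we must compare the dominance of $\lambda$ with that of $\Lambda$.

\begin{lemma}\label{T:dominant}
Suppose that $\lambda\in C$ and that $\Lambda$ is regular. Then $\langle\Lambda,\beta^\vee\rangle\notin\{0,-1,-2,\dots\}$ for every positive root $\beta$ of $\fk h$.
\end{lemma}

\begin{proof}
The value $0$ is excluded by regularity. If negative integers occur, choose $\beta$ giving the largest one. Since $\mathrm{Re}\,\langle\lambda,\beta^\vee\rangle\ge0$, we have $\langle\rho_{\fk m},\beta^\vee\rangle<0$. So $\langle\delta,\beta^\vee\rangle<0$ for some simple root $\delta$ of $\fk m_c$, and $\beta^\vee+\delta^\vee$ is a positive coroot. But $\langle\Lambda,\delta^\vee\rangle=1$. This contradicts either regularity or the choice of $\beta$.
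\end{proof}

Now let $V$ have regular infinitesimal character and let $\lambda\in C$. The module $\cN_\lambda(V)$ is zero unless that character has parameter $\Lambda$, so assume that it does. Let $p$ be the projection of the full flag variety onto $X$. By Lemma \ref{T:dominant} and \cite{BB1}, taking global sections is an equivalence from $\cD_\Lambda$-modules on the full flag variety to $\fk g_c$-modules with this infinitesimal character. Let $\cV$ be the simple $\cD_\Lambda$-module corresponding to $V$.

For any quasi-coherent $\cD_\lambda$-module $\mathcal F$ on $X$, the $\cD_\Lambda$-module $p^*\mathcal F$ has the same global sections as $\mathcal F$. Therefore
\begin{equation}\label{E:yoneda}
\Hom(\cD_\lambda\otimes_{U(\fk g_c)}V,\mathcal F)
=\Hom_{\fk g_c}\bigl(V,\Gamma(\mathcal F)\bigr)=\Hom(\cV,p^*\mathcal F).
\end{equation}
Since $p$ is smooth with connected fibers, $p^*$ is fully faithful and its image is closed under submodules.

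Let us call $\lambda$ an \emph{exponent} of $V$ if $V$ has infinitesimal character $\Lambda$ and $\cV=p^*\cV_X$ for some $\cV_X$. If $\lambda$ is not an exponent, then \eqref{E:yoneda} vanishes for all $\mathcal F$, and $\cN_\lambda(V)=0$. If it is, then \eqref{E:yoneda} shows that $\cD_\lambda\otimes_{U(\fk g_c)}V=\cV_X$, which is simple. In the Beilinson--Bernstein classification for a linear group, $\cV$ is the minimal extension of a connection of rank one on an $L_c$-orbit. The Riemann--Hilbert correspondence now gives the following result.

\begin{proposition}\label{T:simple}
Let $V$ have regular infinitesimal character and let $\lambda\in C$. If $\lambda$ is not an exponent of $V$, then $\cP_\lambda(V)=0$. If it is, then
$$
\cP_\lambda(V)=\mathrm{IC}(\overline Q,\cL),
$$
where $Q$ is an orbit of $L_c\times T$ in $\Xi_c$ and $\cL$ is a local system of rank one on $Q$.
\end{proposition}

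We call $(Q,\cL)$ the \emph{parameter} of $V$ at $\lambda$. Apart from the four exceptional spaces, $V$ has at most one exponent. By Lemma \ref{T:dominant}, this also holds on all spaces when the infinitesimal character is integral.

\section{Spherical Representations}

Fix $\cP=\mathrm{IC}(\overline Q,\cL)$. Number the orbits in $\overline Q$ as $Q=Q_0,Q_1,\dots,Q_r$, in order of nonincreasing dimension. Put $d_j=\dim_\C Q_j$ and $e_j=d_0-d_j$. The sets $U_j=\Xi_c\setminus(Q_{j+1}\cup\dots\cup Q_r)$ are open, and we define
$$
E_j=H^0_{\Xi\cap U_j}(U_j,\cP).
$$
The space we wish to find is $E_r$.

A \emph{twisted orientation} of $Q\cap\Xi$ is a global section of $\cL\otimes\ori$ on $Q\cap\Xi$. Equivalently, it is a locally finite cycle of top dimension on $Q\cap\Xi$ with coefficients in $\cL$. The twisted orientations have a basis indexed by the components on which $\cL\otimes\ori$ is trivial.

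Let $x\in Q_j\cap\Xi$, with $j\ge1$. Choose a small complex ball $B$ centered at $x$, transversal to $Q_j$, of complementary dimension, and stable under conjugation. Choose also a conjugation-stable complement to the isotropy algebra of $x$ in the Lie algebra of $L_c\times T$. Exponentiating it identifies a neighborhood of $x$ in $\Xi_c$ with a neighborhood in $Q_j\times B$, compatibly with conjugation. There $\cP$ is the pullback of $\cP_B[d_j]$, where $\cP_B$ is the intersection complex of $\overline Q\cap B$. The \emph{link}
$$
\Lk_x=\overline Q\cap\partial B
$$
has real dimension $2e_j-1$. Its real part $\Lk_x\cap\Xi$ has dimension at most $e_j-1$.

Fix an orientation of $Q_j\cap\Xi$ at $x$. An element $\gamma\in E_{j-1}$ then restricts to an element of $H^0_{\Lk_x\cap\Xi}(\Lk_x,\cP_B)$, the cycle cut out by $\gamma$ on the real part of the link. Forgetting the support, we obtain its class
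\begin{equation}\label{E:link}
\partial_x\gamma\in H^0(\Lk_x,\cP_B)=IH_{e_j-1}(\Lk_x,\cL).
\end{equation}
If the link is a manifold over which $\cL$ extends, this is the ordinary homology class of that cycle.

\begin{lemma}\label{T:step}
The space $E_0$ is the space of twisted orientations of $Q\cap\Xi$. For $j\ge1$ the restriction $E_j\to E_{j-1}$ is injective. Its image consists of the $\gamma$ such that $\partial_x\gamma=0$ for one point $x$ in each component of $Q_j\cap\Xi$.
\end{lemma}

\begin{proof}
Let $i_j$ be the inclusion of $Q_j$. The cohomology sheaves $\mathcal C_j^k$ of $i_j^!\cP$ are local systems. If $Q_j\cap\Xi$ is not empty, it has real codimension $d_j$ in $Q_j$, and multiplication by $\sqrt{-1}$ identifies its normal bundle with its tangent bundle. The Thom isomorphism gives
\begin{equation}\label{E:thom}
H^k_{Q_j\cap\Xi}(U_j,\cP)=H^{k-d_j}\bigl(Q_j\cap\Xi,\;i_j^!\cP\otimes\ori\bigr).
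\end{equation}
Since $i_0^!\cP=\cL[d_0]$, this proves the first assertion.

For $j\ge1$, the defining property of the intersection complex says that $\mathcal C_j^k=0$ for $k\le-d_j$. So \eqref{E:thom} vanishes for $k=0$. For $k=1$ it is the space of sections of $\mathcal C_j^{1-d_j}\otimes\ori$. The long exact sequence of cohomology with supports becomes
\begin{equation}\label{E:les}
0\longrightarrow E_j\longrightarrow E_{j-1}\overset{\delta}{\longrightarrow}
\Gamma\bigl(Q_j\cap\Xi,\;\mathcal C_j^{1-d_j}\otimes\ori\bigr).
\end{equation}
A section of a local system vanishes if it vanishes at one point of each component. It thus remains to identify the value of $\delta\gamma$ at $x$.

The sequence \eqref{E:les} is compatible with restriction to the product neighborhood of $x$. The value in question is therefore the image of the restriction of $\gamma$ under the connecting map
$$
H^0_{(B\cap\Xi)\setminus x}(B\setminus x,\cP_B)\longrightarrow H^1_{\{x\}}(B,\cP_B).
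$$
By naturality in the support, this map factors through $H^0(B\setminus x,\cP_B)=H^0(\Lk_x,\cP_B)$, where the image of $\gamma$ is $\partial_x\gamma$. Finally, $H^k(B,\cP_B)$ is the stalk cohomology of $\cP_B$ at $x$, which is zero for $k\ge0$. So $H^0(B\setminus x,\cP_B)\to H^1_{\{x\}}(B,\cP_B)$ is an isomorphism.
\end{proof}

We say that a twisted orientation $\gamma$ has \emph{vanishing links} if $\partial_x\gamma=0$ on $Q_1\cap\Xi$, then on $Q_2\cap\Xi$, and so on up to $Q_r\cap\Xi$. By the lemma, each condition makes sense once the earlier ones hold, no choices of extension are involved, and the outcome does not depend on the numbering. Combining Lemmas \ref{T:sum} and \ref{T:step} with Propositions \ref{T:general} and \ref{T:simple}, we arrive at our main theorem.

\begin{theorem}\label{T:main}
Let $V$ be an irreducible $(\fk g_c,K^d)$-module with regular infinitesimal character. Then $\cM(V)$ is the direct sum of the spaces $\cM_\lambda(V)$ over the exponents $\lambda$ of $V$. If $(Q,\cL)$ is the parameter of $V$ at $\lambda$, then $\cM_\lambda(V)$ is isomorphic to the space of twisted orientations of $Q\cap\Xi$ with vanishing links.

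In particular, $V$ is spherical if and only if, for some exponent, $Q$ meets $\Xi$ and $Q\cap\Xi$ has a nonzero twisted orientation with vanishing links.
\end{theorem}

\noindent{\it Remarks:}
\begin{enumerate}
\item Let $V$ have finite dimension. It has an exponent exactly when $\fk m$ acts trivially on $V/\fk nV$. In that case $\overline Q=\Xi_c$, and $\cL$ extends to the flat line bundle with fiber $(V/\fk nV)^*$. This bundle has a nonzero flat section over $\Xi$ exactly when $M$ acts trivially on the fiber. We recover the Cartan--Helgason theorem.

\item Suppose the infinitesimal character is integral. By \cite{LV}, the group in \eqref{E:link} is zero for even $e_j$. For odd $e_j$ its dimension is a sum of the coefficients $\mu$ of Kazhdan--Lusztig--Vogan polynomials. Thus only the real orbits joined to $V$ by a nonzero $\mu$ impose conditions.

\item The space $\cM_\lambda(V)$ depends only on $(Q,\cL)$. Tensoring $\cV_X$ with the line bundle of a character of $T$ does not change this pair. So $\dim\cM_\lambda(V)$ is unchanged by translation by highest weights of finite-dimensional spherical representations, as long as $\Lambda$ stays regular.
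\end{enumerate}

\section{The Case of Non-regular $\lambda$}

Some hypothesis is needed in Theorem \ref{T:main}. Take $G=\mathrm{SL}(2,\C)$, $\sigma=\theta$, and let $V$ be the spherical principal series with $\lambda=0$. The simple $\cD_\lambda$-module with sections $V$ is supported on the closed orbit, which has no real points. Yet $V$ has a $K$-fixed vector.

This does not happen when $G$ is split, that is, when $G^d/H^d$ has the same rank as $G_c$. Examples are $\mathrm{SL}(n,\R)/\mathrm{SO}_0(p,q)$, $\mathrm{SU}(p,q)/\mathrm{SO}_0(p,q)$, $\mathrm{SL}(n,\C)/\mathrm{SO}(n,\C)$ and $\mathrm{Sp}(n,\R)/\mathrm U(p,q)$.

Assume that $G$ is split. Then $X$ is the full flag variety and $Z\cong\mathbb D$, so the infinitesimal character of $V$ determines a single $\lambda\in C$. By \cite{BB1}, the functor $\Gamma$ is exact on $\cD_\lambda$-modules, and $\cD_\lambda\otimes_{U(\fk g_c)}V$ has a unique simple quotient $\cV$. We have $\Gamma(\cV)=V$, and the other composition factors have no nonzero global sections. We define the parameter $(Q,\cL)$ by means of $\cV$.

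\begin{theorem}\label{T:split}
Suppose that $G$ is split, and let $V$ be any irreducible $(\fk g_c,K^d)$-module. Then $\cM(V)$ is isomorphic to the space of twisted orientations of $Q\cap\Xi$ with vanishing links.
\end{theorem}

\begin{proof}
By \eqref{E:hyper} and Lemma \ref{T:step}, it suffices to show that every homomorphism $\cN_\lambda(V)\to\cB$ factors through the pullback of $\cV$. Let $\mathcal K$ be a composition factor with $\Gamma(\mathcal K)=0$, and let $\cP_1$ be the corresponding perverse sheaf on $\Xi_c$. By left exactness of $\Hom$, we need only prove that $H^0_\Xi(\Xi_c,\cP_1)=0$.

We use the vanishing criterion for sections of simple modules (\cite{Ka}, Section 8). The roots orthogonal to $\lambda$ are spanned by simple roots. The criterion then gives a simple root $\alpha$ with $\langle\lambda,\alpha^\vee\rangle=0$ such that $\mathcal K$ is, up to a line bundle, a pullback under the $\mathbb P^1$-fibration $X\to X_\alpha$.

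Let $P_\alpha\supset P_c$ be the parabolic subgroup defining $X_\alpha$. Consider the fibration $\Xi_c\to G_c/M[P_\alpha,P_\alpha]$, which is defined over $\R$. Its fiber is $\Phi=(\C^2\setminus0)/\{\pm1\}$, and $\cP_1$ is locally constant along the fibers. The fundamental group of $\Phi$ has order two. It is generated by the loop $t\mapsto\alpha^\vee(e^{\pi it})$, $0\le t\le1$, in $T$. The monodromy of $\cP_1$ along this loop is
$$
e^{\pi i\langle\lambda-\rho,\,\alpha^\vee\rangle}=-1 .
$$
Hence, over a small open set $U$ of the base, $\cP_1=\cP'\boxtimes\varepsilon[2]$, where $\varepsilon$ is the nontrivial local system of rank one on $\Phi$.

Near the image of a point of $\Xi$, we take this trivialization from a local section with values in $G$ at real points. Then the point lies in $U(\R)\times\Phi_0$, where $\Phi_0=(\R^2\setminus0)/\{\pm1\}$, and this set is open in $\Xi$. The surface $\Phi_0$ is orientable, so on this set
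$$
R\Gamma_\Xi(\cP_1)=R\Gamma_{U(\R)}(\cP')\boxtimes\varepsilon|_{\Phi_0}.
$$
A half circle in $\R^2$ generates the fundamental group of $\Phi$, so $\varepsilon|_{\Phi_0}$ is nontrivial. Thus the sheaf of hyperfunction solutions has monodromy $-1$ along $\Phi_0$, and every global section of it is zero.
\end{proof}

\section{Evaluation of the Links}

We keep the hypotheses of Theorem \ref{T:main} or Theorem \ref{T:split}. In two situations the conditions on the links reduce to orientability and Euler characteristics.

\begin{proposition}\label{T:small}
Suppose that $\overline Q$ has a small resolution $f:Y\to\overline Q$, defined over $\R$, and that $\cL$ extends to a local system on $Y$. Put $Y_\Xi=Y(\R)\cap f^{-1}(\Xi)$. Then $\dim\cM_\lambda(V)$ is the number of components of $Y_\Xi$ on which $\cL\otimes\ori$ is trivial.
\end{proposition}

\begin{proof}
We have $\cP=Rf_*\cL[d_0]$. By Poincar\'e duality on $Y$, $H^0_\Xi(\Xi_c,\cP)$ is the Borel--Moore homology group $H_{d_0}(f^{-1}(\Xi),\cL)$. Over the open set where $f$ is an isomorphism, the points of $f^{-1}(\Xi)$ are real. Over a stratum of complex codimension $e>0$, the real points of the stratum have dimension at most $d_0-e$, and the fibers have real dimension less than $e$. So $f^{-1}(\Xi)\setminus Y_\Xi$ has dimension less than $d_0$. The group therefore equals $H_{d_0}(Y_\Xi,\cL)=\Gamma(Y_\Xi,\cL\otimes\ori)$.
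\end{proof}

\begin{corollary}\label{T:unitary}
Let $V$ be unitary, with the infinitesimal character of a finite-dimensional representation. Then $\dim\cM(V)\le1$. Equality holds if and only if $V$ has an exponent, $Q$ meets $\Xi$, and $\cL\otimes\ori$ is trivial on the manifold $\overline Q\cap\Xi$.
\end{corollary}

\begin{proof}
By \cite{SR}, $V$ is a derived functor module $A_{\fk q}(\mu)$ in the good range. By the duality theorem of \cite{HMSW}, $\cV$ is then the direct image of a line bundle on a smooth closed subvariety. This subvariety is the preimage of a closed $L_c$-orbit in a partial flag variety. There is at most one exponent. We may assume that there is one and that $Q$ meets $\Xi$, since otherwise $\cM(V)=0$. Proposition \ref{T:small} applies with $Y=\overline Q$, and it remains to show that $\overline Q\cap\Xi$ is connected.

Let $P_1\supset P_c$ be the group of right translations preserving the preimage of $\overline Q$ in $G_c$. It is defined over $\R$, because $\overline Q$ is. The image $Y_1$ of $\overline Q$ in $G_c/P_1$ is a single closed $L_c$-orbit, and it has a real point. The real points of a projective homogeneous variety of a connected reductive group form a connected set (\cite{BT}). Hence $Y_1(\R)$ and $P_1(\R)/P$ are connected. Now $(\overline Q\cap\Xi)/A$ is a fiber bundle over the first of these with the second as fiber. This completes the proof.
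\end{proof}

The next result rests on the fact that the self-intersection of a real locus is, up to sign, its Euler characteristic. This device comes from the topology of real algebraic curves (\cite{Arn}).

\begin{proposition}\label{T:euler}
Suppose that $\overline Q\cap B$ is, over $\R$, a neighborhood of the vertex in the cone over a smooth connected projective variety $Y$ of dimension $k=e_j-1\ge1$. Assume that the cohomology of $Y$ is spanned by algebraic cycles and that $\cL$ is trivial on $Q\cap B$. Let $\gamma\in E_{j-1}$. Write the projection to $Y(\R)$ of the cycle cut out by $\gamma$ on the link as $\sum c_i[Y_i]$, where the $Y_i$ are the orientable components of $Y(\R)$. Then
$$
\partial_x\gamma=0\quad\Longleftrightarrow\quad c_i\,\chi(Y_i)=0\ \text{ for all } i .
$$
\end{proposition}

\begin{proof}
The link is a circle bundle over $Y$, with Gysin sequence
$$
H_{k+1}(Y)\longrightarrow H_{k-1}(Y)\longrightarrow H_k(\Lk_x)\longrightarrow H_k(Y).
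$$
The first arrow is bijective by the hard Lefschetz theorem, so the last is injective. Hence $\partial_x\gamma=0$ if and only if $\sum c_i[Y_i]=0$ in $H_k(Y)$. If $k$ is odd, then $H_k(Y)$ and all the $\chi(Y_i)$ vanish, and we are done.

Let $k$ be even. The Fubini--Study form vanishes on $Y(\R)$, so the classes $[Y_i]$ are primitive. They have Hodge type $(k/2,k/2)$ by hypothesis. By the Hodge--Riemann relations, the intersection form is definite on their real span. They are mutually orthogonal because the $Y_i$ are disjoint. The normal bundle of $Y_i$ is isomorphic to its tangent bundle, so $[Y_i]^2=\pm\chi(Y_i)$. Therefore $[Y_i]=0$ when $\chi(Y_i)=0$, and the remaining classes are linearly independent.
\end{proof}

We close with a family in which the answer is decided by a singularity of arbitrarily large codimension. Let $n\ge4$, let $G=\mathrm{SL}(n,\R)\times\mathrm{SL}(n,\R)$, and let $\sigma$ exchange the factors. Then $G^d/H^d=\mathrm{SL}(n,\C)/\mathrm{SO}(n,\C)$, and $X$ consists of pairs $(F,F')$ of complete flags in $\C^n$. The variety
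$$
\Omega=\{(F,F')\mid F_1\subset F'_{n-1},\ F'_1\subset F_{n-1}\}
$$
is the closure of an $L_c$-orbit. Let $\beta=\omega_1+\omega_{n-1}$ be the highest root, and put $\lambda=\rho+(\beta,\beta)$. Let $V_n$ be the irreducible module of global sections of the intersection cohomology module of $\Omega$, twisted by the line bundle of weight $(\beta,\beta)$.

\begin{corollary}
The multiplicity of $V_n$ on $\mathrm{SL}(n,\C)/\mathrm{SO}(n,\C)$ is $1$ if $n$ is even and $0$ if $n$ is odd.
\end{corollary}

\begin{proof}
The variety $\Omega$ is cut out by two sections of line bundles, of weights $(\omega_1,\omega_{n-1})$ and $(\omega_{n-1},\omega_1)$. They are transversal except along $\Omega_0=\{F_1=F'_1,\ F_{n-1}=F'_{n-1}\}$. Since $X(\R)$ is orientable, the orientation sheaf of $(\Omega\setminus\Omega_0)(\R)$ is the sign local system of the real line bundle of weight $(\beta,\beta)$. The restriction of $\cL$ to the real points is the pullback of the same system, as in Remark (1) of Section 4. The real points of the dense orbit form a bundle of cells over a real flag manifold, so $(\Omega\setminus\Omega_0)(\R)$ is connected. It thus has exactly one twisted orientation $\gamma$, up to a scalar.

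To find the singularity along $\Omega_0$, take $F$ to be the standard flag. Let $F'_1$ be spanned by $(1,x_2,\dots,x_{n-1},0)$, and let $F'_{n-1}$ be the kernel of $(0,y_2,\dots,y_{n-1},1)$. We see that $\Omega$ is locally, over $\R$, the product of $\Omega_0$ and the cone $\sum x_iy_i=0$. The proof of Lemma \ref{T:step} uses only such a product structure, so it applies to the two strata over $\Omega\setminus\Omega_0$ and $\Omega_0$.

The real link is $S^{n-3}\times S^{n-3}$. Its quotient by $\pm1$ is the real projective quadric $Y(\R)$, which is connected and orientable. So $\gamma$ projects to a nonzero multiple of the fundamental cycle of $Y(\R)$. Finally, $\chi(Y(\R))$ is $0$ for even $n$ and $2$ for odd $n$. The result follows from Proposition \ref{T:euler}.
\end{proof}

For odd $n$ the real locus in this example is a twisted cycle in ordinary homology, and still $V_n$ is not spherical. Intersection homology therefore cannot be dispensed with in Theorem \ref{T:main}.

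\end{document}
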